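\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[UKenglish]{babel}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator*{\Ex}{\mathbb{E}}

\begin{document}

\title{Almost polynomial hardness of hypergraph colourings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A colouring of a hypergraph is proper if no edge is monochromatic, and linearly ordered (LO) if the largest colour of each edge occurs in it only once. H{\aa}stad, Martinsson, Nakajima, and \v{Z}ivn\'y showed how to LO colour an LO 2-colourable 3-uniform hypergraph with $\log n$ colours~[APPROX'24]. It was open whether polylogarithmically many colours can be achieved under every constant promise on 3-uniform hypergraphs. For larger uniformity, the strongest known hardness result was for $2^{(\log n)^{1/10-o(1)}}$ colours. We give two short reductions. They show that it is quasi-NP-hard to colour a 5-colourable 4-uniform hypergraph with $2^{(\log n)^{1-\varepsilon}}$ colours, to colour a 5-colourable 3-uniform hypergraph with $2^{(\log n)^{1/2-\varepsilon}}$ colours, and to LO colour an LO 5-colourable 3-uniform hypergraph with $2^{(\log n)^{1/3-\varepsilon}}$ colours. The first bound also holds for 2-colourable hypergraphs of a fixed larger uniformity.
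\end{abstract}

\section{Introduction}

A hypergraph is \emph{$k$-colourable} if its vertices can be given $k$ colours so that no edge is monochromatic. In \emph{approximate hypergraph colouring} we receive a $k$-colourable $r$-uniform hypergraph on $n$ vertices, where $k$ and $r$ are constants, and try to colour it with few colours. For $r\geq3$, no constant number of colours can be achieved unless $\mathrm{P}=\mathrm{NP}$~\cite{DRS}. The known algorithms use $n^{\Omega(1)}$ colours, for instance about $n^{1/5}$ when $k=2$ and $r=3$~\cite{KNS}.

Much better algorithms exist under a stronger promise. A \emph{linearly ordered} (LO) $k$-colouring uses the colours $0,\ldots,k-1$ and gives the largest colour of each edge to exactly one of its vertices~\cite{BBB}. H{\aa}stad, Martinsson, Nakajima, and \v{Z}ivn\'y~\cite{HMNZ} find, in polynomial time, an LO colouring of an LO 2-colourable 3-uniform hypergraph with only $\log n$ colours. (All logarithms are to base 2.) This raises the question whether so few colours are the rule or the exception. As far as we know, a polylogarithmic number of colours had not been ruled out for 3-uniform hypergraphs under any constant promise, for either notion of colouring. For larger constant uniformity, the best hardness result was for $2^{(\log n)^{1/10-o(1)}}$ colours~\cite{KS17,Var,Hua}.

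Our main result raises the exponent $1/10$ to $1-\varepsilon$, and gives the exponent $1/2-\varepsilon$ already for 3-uniform hypergraphs. We call a problem \emph{quasi-NP-hard} if every problem in NP reduces to it in deterministic quasi-polynomial time.

\begin{theorem}\label{thm:main}
Let $\varepsilon>0$. In each of the following cases it is quasi-NP-hard to distinguish $r$-uniform hypergraphs on $n$ vertices that are $k$-colourable from those that cannot be coloured with $2^{(\log n)^{\gamma-\varepsilon}}$ colours:
\begin{enumerate}
\item[(i)] $r=3$, $k=5$ and $\gamma=1/2$;
\item[(ii)] $r=4$, $k=5$ and $\gamma=1$;
\item[(iii)] $r=147$, $k=2$ and $\gamma=1$.
\end{enumerate}
\end{theorem}

As $n$ colours always suffice, the exponent $\gamma=1$ is optimal. Our second result shows that the algorithm of~\cite{HMNZ} has no analogue for LO 5-colourable hypergraphs.

\begin{theorem}\label{thm:lo}
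Let $\varepsilon>0$. It is quasi-NP-hard to distinguish 3-uniform hypergraphs on $n$ vertices that are LO 5-colourable from those that have no LO colouring with $2^{(\log n)^{1/3-\varepsilon}}$ colours.
\end{theorem}

The algorithms of~\cite{HMNZ} exploit a linear equation that the promised colouring satisfies on each edge. In our instances the promised colouring comes from equations that hold only approximately. Suppose that the vertices are placed on the circle $\mathbb{R}/\Z$ so that each edge $(x,y,z)$ has $x-2y+z$ close to $1/2$. Cutting the circle into five equal arcs then colours every edge properly. We may therefore add a bounded amount of noise to a linearity test without losing perfect completeness. Section~\ref{sec:mod} shows that this is enough noise to prove Theorem~\ref{thm:main}. Section~\ref{sec:torus} proves Theorem~\ref{thm:lo}. There the noise is occasionally too large, and a top colour repairs the edges on which this happens.

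Both reductions start from the \emph{clause--variable game} of a 3-CNF formula $\Phi$ with three distinct variables per clause. One prover receives a uniformly random clause and answers with one of its seven satisfying assignments. The other receives a uniformly random variable of that clause and answers with a bit. They win if their answers agree. In the \emph{$R$-fold repetition} of a game, the provers receive $R$ independent questions at once and must win all $R$ copies. The \emph{value} of a game is the largest possible winning probability.

\begin{theorem}[\cite{AS,ALMSS,Raz,Hol}]\label{thm:pcp}
\leavevmode
\begin{enumerate}
\item[(a)] If a two-prover game has value at most $1-\eta$ and at most $s\geq2$ answers per question, then its $R$-fold repetition has value at most $2^{-\Omega(\eta^3R/\log s)}$.
\item[(b)] There is an $\varepsilon_0>0$ for which it is NP-hard to distinguish satisfiable formulas from \emph{no-instances}: formulas whose $R$-fold repeated clause--variable game has value at most $2^{-\varepsilon_0R}$ for every $R$.
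\end{enumerate}
\end{theorem}

Throughout, $N$ is the size of $\Phi$, which we may assume to be large. In the repeated game we write $u$ for the tuple of clauses and $v$ for the tuple of variables.

\paragraph{Related work.} For 3-uniform hypergraphs, Dinur, Regev, and Smyth~\cite{DRS} proved quasi-NP-hardness for $k=2$ and $\Omega((\log\log n)^{1/3})$ colours. Guruswami et al.~\cite{GHHSV} reached $(\log n)^{\Omega(1/\log\log\log n)}$ colours for $k=3$, and very recently Bhangale, KM, and Rubin-Toles~\cite{BKR} reached $(\log n)^{\Omega(1)}$ colours for $k=2$. For larger uniformity, the polylogarithmic barrier was passed in~\cite{GHHSV}. Khot and Saket~\cite{KS17} then obtained $2^{(\log n)^{\Omega(1)}}$ colours for $(k,r)=(2,12)$, Varma~\cite{Var} did the same for $(2,8)$ and $(4,4)$, and Huang~\cite{Hua} raised the exponent to $1/10-o(1)$. Some of these results have smaller $k$ or $r$ than ours, so they are not subsumed by Theorem~\ref{thm:main}. The bound $2^{(\log n)^{1-\varepsilon}}$ was known for hypergraphs that become 2-colourable after a few vertices are deleted~\cite{KS14}.

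For graphs, NP-hardness for every constant number of colours was established only recently~\cite{FMW,OAI}. It carries over to LO $k$-colourable 3-uniform hypergraphs with $k\geq4$~\cite{FNOTW}. For LO 2-colourable hypergraphs, Krokhin and Vagnozzi~\cite{KV} proved that finding an LO 3-colouring is NP-hard, and Bedert et al.~\cite{BNOZ} improved the constant in the bound of~\cite{HMNZ}.

Several of our ingredients have appeared before. Colouring by arcs of a circle, with a bound on the total error, gives perfect completeness in the graph reduction of~\cite{OAI}. Noisy linearity tests and their Fourier analysis go back to H{\aa}stad~\cite{Has}. Lemma~\ref{lem:forms} is a sparse and robust form of the hardness of lattice problems in the $\ell_\infty$ norm. Its proof decodes short integer combinations of assignments, as in~\cite{DKRS,Din}, after a multilinearity test in the style of~\cite{BFL,BLR}. Our comparison of overlapping subgroups is a version of the covering property of Khot and Safra~\cite{KSaf}. Finally, Lemma~\ref{lem:torus} is a much smaller substitute for the $t$-agreeing families of Austrin, Bhangale, and Potukuchi~\cite{ABP}. Its geometry is that of the foam problem studied in~\cite{FKO}.

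\section{\texorpdfstring{Reduction based on equations modulo $q$}{Reduction based on equations modulo q}}\label{sec:mod}

In this section $q$ is odd. For $x\in\Z_q$, let $|x|$ be the least absolute value of an integer congruent to $x$. Our first goal is to show that it is hard to make many sparse linear forms small at the same time. We need two facts about \emph{multi-additive} maps, that is, maps that are homomorphisms in each argument.

\begin{lemma}\label{lem:multi}
Let $A_1,\ldots,A_h,B$ be finite Abelian groups and $f\colon A_1\times\cdots\times A_h\to B$. Suppose that for each $i$, and for uniformly random arguments, the expression
\begin{equation}\label{eq:add}
f(\ldots,\sigma_i+\sigma_i',\ldots)-f(\ldots,\sigma_i,\ldots)-f(\ldots,\sigma_i',\ldots)
\end{equation}
is non-zero with probability at most $\eta$. Then $f$ differs from some multi-additive map on at most a $44^h\eta$ fraction of the inputs. Moreover, two distinct multi-additive maps differ on at least a $2^{-h}$ fraction of the inputs.
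\end{lemma}

\begin{proof}
A non-zero homomorphism is non-zero on at least half of its domain, and the last claim follows by induction.

For $h=1$ the first claim holds with the bound $6\eta$; this is the linearity test of~\cite{BLR}. For $h>1$, replace each function $f(\cdot,\sigma_2,\ldots,\sigma_h)$ by a nearest homomorphism. This changes at most a $6\eta$ fraction of the values, so \eqref{eq:add} is now non-zero with probability at most $19\eta$. View the new function as a map from $A_2\times\cdots\times A_h$ to $\operatorname{Hom}(A_1,B)$. For this map \eqref{eq:add} is non-zero with probability at most $38\eta$. Induction gives the bound $6\eta+44^{h-1}\cdot38\eta\leq44^h\eta$.
\end{proof}

When $A_i=\Z_q^{\Sigma_i}$ and $B=\Z_q$, the multi-additive maps are exactly the maps
\[
\sigma\mapsto\xi[\sigma]=\sum_x\xi(x)\,\sigma_1(x_1)\cdots\sigma_h(x_h),\qquad\text{where }\xi\colon\Sigma_1\times\cdots\times\Sigma_h\to\Z_q.
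\]

\begin{lemma}\label{lem:sparse}
Let $K\geq1$ and $q\geq24\cdot6^hK$. Suppose that $|\xi[\sigma]|>K$ has probability at most $18^{-h}/4$ when the entries of $\sigma$ are independent uniform signs. Then $\xi$ has at most $4^{h+1}K^2$ non-zero entries.
\end{lemma}

\begin{proof}
Let $\zeta(x)$ be the integer of least absolute value congruent to $2^h\xi(x)$. As $q$ is odd, $\zeta$ and $\xi$ have the same support. For a box $S=S_1\times\cdots\times S_h$, let $\zeta_S$ be the restriction of $\zeta$ to $S$, and compute $\zeta_S[\sigma]$ over the integers. For $I\subseteq[h]$, let $\sigma^I$ be obtained from $\sigma$ by negating $\sigma_i$ on $S_i$ for each $i\in I$. Then
\[
\zeta_S[\sigma]\equiv\sum_{I\subseteq[h]}(-1)^{|I|}\,\xi[\sigma^I]\pmod q.
\]
Each $\sigma^I$ is uniformly distributed. Hence $\zeta_S[\sigma]$ is within $2^hK$ of a multiple of $q$, except with probability at most $9^{-h}/4$.

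We show by induction on $|S|$ that $\|\zeta_S\|_2\leq2^{h+1}K$, which for the full box proves the lemma. For a single point this follows from the previous paragraph. A larger box is the union of two smaller ones, so $\|\zeta_S\|_2\leq2^{h+2}K$. Since $\Ex\zeta_S[\sigma]^2=\|\zeta_S\|_2^2$, Chebyshev's inequality shows that $|\zeta_S[\sigma]|\geq q/2$ has probability at most $9^{-h}/9$.

Now suppose that $\|\zeta_S\|_2>2^{h+1}K$. Bonami's lemma~\cite[Chapter~9]{OD} gives $\Ex\zeta_S[\sigma]^4\leq9^h\|\zeta_S\|_2^4$. So by the Paley--Zygmund inequality, $|\zeta_S[\sigma]|>2^hK$ has probability at least $9^{-h}/2$. Thus $2^hK<|\zeta_S[\sigma]|<q/2$ has probability more than $9^{-h}/4$, a contradiction.
\end{proof}

In the next lemma it is important that a variable can be described with only $O(K^{\varepsilon}\log N)$ bits, although the gap is $K$.

\begin{lemma}\label{lem:forms}
For every $\varepsilon>0$ there is an integer $w\geq2$ with the following property. Given $\Phi$, an integer $K\geq w$ and an odd $q\in[wK,3wK]$, we can construct in time $N^{O(K^{\varepsilon})}$ a set $\mathcal L$ of linear forms over $\Z_q$ in variables $\{y_0\}\cup Y$, each involving at most $w$ variables, such that:
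\begin{enumerate}
\item If $\Phi$ is satisfiable, then some assignment with $y_0=1$ gives $|\ell|\leq1$ for all $\ell\in\mathcal L$.
\item If $\Phi$ is a no-instance, then there is a distribution on $\mathcal L$ under which every assignment with $y_0\neq0$ gives $|\ell|>K$ with probability at least $1/w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h=\lceil30/(\varepsilon_0\varepsilon)\rceil$, and let $w$ be sufficiently large in terms of $h$. Put $R_0=\lceil5\log K/(\varepsilon_0h)\rceil$, so that $7^{R_0}\leq7K^{\varepsilon/2}$. Repeat the clause--variable game $hR_0$ times. For a no-instance the value is then at most $K^{-5}$.

Split the repetitions into $h$ equal blocks. The answers to any question form a product $\Sigma_1\times\cdots\times\Sigma_h$ with $|\Sigma_i|\leq7^{R_0}$. The map that sends an answer to $u$ to the matching answer to $v$ is a product $\pi=\pi_1\times\cdots\times\pi_h$.

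For each $u$ and each $\sigma\in\prod_i\Z_q^{\Sigma_i}$ we have a variable $y_u(\sigma)$. Likewise we have variables $y_v(\sigma)$ for each $v$. Let $\sigma_I$ be obtained from $\sigma$ by setting $\sigma_i=0$ for $i\notin I$, and write
\[
\tilde y_u(\sigma)=\sum_{I\subseteq[h]}(-1)^{h-|I|}\,y_u(\rho+\sigma_I),
\]
where $\rho$ is uniformly random. Each point $\rho+\sigma_I$ is uniform, and if $y_u$ is multi-additive then $\tilde y_u(\sigma)=y_u(\sigma)$.

To sample a form, choose a pair of questions $(u,v)$ from the game and a uniform $\mu\in\Z_q$. Then output one of the following, each with probability $1/4$:
\begin{enumerate}
\item[(A)] $\mu$ times the expression \eqref{eq:add} for $y_u$, with uniform $i$ and uniform arguments;
\item[(B)] $\mu\cdot(\tilde y_u(\sigma_1\circ\pi_1,\ldots,\sigma_h\circ\pi_h)-y_v(\sigma))$, with uniform $\sigma$;
\item[(C)] $\mu\cdot(\tilde y_u(\mathbf 1,\ldots,\mathbf 1)-y_0)$;
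\item[(D)] $\tilde y_u(\sigma)$, where the entries of $\sigma$ are independent uniform signs.
\end{enumerate}
Let $\mathcal L$ be the set of possible outputs. It can be listed in time $N^{O(hR_0)}q^{O(h7^{R_0})}=N^{O(K^{\varepsilon})}$.

A satisfying assignment of $\Phi$ gives an answer $x$ to each question. Give the variable indexed by that question and by $\sigma$ the value $\prod_i\sigma_i(x_i)$, and set $y_0=1$. Then the forms (A)--(C) vanish and the forms (D) equal $\pm1$.

Now let $\Phi$ be a no-instance, and suppose that an assignment with $y_0\neq0$ gives $|\ell|>K$ with probability less than $1/w$. For all questions, let $\xi_u[\cdot]$ and $\xi_v[\cdot]$ be multi-additive maps nearest to $y_u$ and $y_v$. Call a probability \emph{small} if it is at most $C_h/w$ for some $C_h$ that depends only on $h$. With probability at least $1/2$, the pair $(u,v)$ is such that each of (A)--(D) exceeds $K$ with small conditional probability. Fix such a pair.

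If $x\neq0$, then $\mu x$ is uniform on a subgroup of order at least 3. As $K\leq q/12$, it follows that $|\mu x|>K$ with probability at least $1/2$. So the expressions that are multiplied by $\mu$ in (A)--(C) are non-zero with small probability. By (A) and Lemma~\ref{lem:multi}, for each fixed $\sigma$ we have $\tilde y_u(\sigma)=\xi_u[\sigma]$ except with small probability.

By (C), the entries of $\xi_u$ sum to $y_0$. By (B) and the last claim of Lemma~\ref{lem:multi}, we have $\xi_v(a)=\sum_{x:\pi(x)=a}\xi_u(x)$ for all $a$. In particular $\xi_v\neq0$. By (D) and Lemma~\ref{lem:sparse}, the support of $\xi_u$ has size at most $4^{h+1}K^2$.

Let the provers answer with uniformly random elements of the supports of $\xi_u$ and $\xi_v$, whenever these are non-empty. For the pairs above, every element of the support of $\xi_v$ has a preimage in the support of $\xi_u$. So the provers win with probability at least $1/(2\cdot4^{h+1}K^2)>K^{-5}$, a contradiction.
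\end{proof}

The edges of our hypergraphs are perturbed additive configurations. In case (i) of Theorem~\ref{thm:main}, a \emph{configuration} in an Abelian group is a progression $(a,a+d,a+2d)$. In case (ii) it is a $2\times2$ array $(a_i+b_j)$, and in case (iii) it is a $3\times49$ array of this form. We number the entries $\theta_1,\ldots,\theta_r$. In a \emph{random} configuration the parameters are independent and uniform. For a character $\chi$ we write $\hat g(\chi)=\Ex_\theta g(\theta)\overline{\chi(\theta)}$.

\begin{lemma}\label{lem:count}
Let $(\theta_1,\ldots,\theta_r)$ be a random configuration in an Abelian group $G$ of odd order.
\begin{enumerate}
\item For $g_1,\ldots,g_r\colon G\to[-1,1]$ and each $i$, we have $|\Ex\prod_jg_j(\theta_j)|\leq\max_\chi|\hat g_i(\chi)|$.
\item Let $g\colon G\to[0,1]$ have mean at least $1/c$, where $c\geq2$. For arrays, $\Ex\prod_jg(\theta_j)\geq c^{-r}$. For progressions in a vector space over $\F_p$, with $p$ prime, $\Ex\prod_jg(\theta_j)\geq c^{-O(\log p)}$.
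\end{enumerate}
\end{lemma}

\begin{proof}
Both parts are standard.
\begin{enumerate}
\item For progressions the expectation is $\sum_\chi\hat g_1(\chi)\hat g_2(\chi^{-2})\hat g_3(\chi)$, and we apply Cauchy--Schwarz and Parseval. For arrays, fix all parameters except the two that define $\theta_i$. What remains has the form $\Ex f(a)f'(b)g_i(a+b)$ with $|f|,|f'|\leq1$, and it is bounded in the same way.

\item For arrays, the columns are independent once the $a_i$ are fixed, and the entries of a single column are independent. So the claim follows from Jensen's inequality.

For progressions we use the averaging argument of Varnavides~\cite{Varn}. Ellenberg and Gijswijt~\cite{EG} proved that a subset of $\F_p^m$ without non-constant progressions has size at most three times the number of points of $\{0,\ldots,p-1\}^m$ with coordinate sum at most $(p-1)m/3$. By Hoeffding's inequality this is at most $3e^{-m/18}p^m$. Choose $m=O(\log c)$ with $3e^{-m/18}\leq1/(2c)$.

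Take a uniformly random affine map $\phi\colon\F_p^m\to G$, and select each $x\in\F_p^m$ independently with probability $g(\phi(x))$. Write $\Lambda=\Ex\prod_jg(\theta_j)$. On average we select at least $p^m/c$ points and at most $p^{2m}\Lambda$ non-constant progressions. Deleting one point from each such progression shows that $p^m/c-p^{2m}\Lambda\leq p^m/(2c)$. Hence $\Lambda\geq p^{-m}/(2c)$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a small rational $\varepsilon>0$ and let $w$ be given by Lemma~\ref{lem:forms}. Put
\[
K=\lceil(\log N)^{1/\varepsilon}\rceil\qquad\text{and}\qquad c=2^{\lceil K^{1-\varepsilon}\rceil}.
\]
Choose a prime power $q=p^b$ in $[wK,3wK]$, with $b=1$ in case (i) and with $p=3$ in the other two cases. Construct $\mathcal L$ by Lemma~\ref{lem:forms}, and put $t=\lceil pK\log^5K\rceil$.

\medskip\noindent\emph{The hypergraph.}
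We work in the group $\Z_q\times(\Z_q^Y)^t$ and write $e_0=(1,0,\ldots,0)$. The vertices are the elements that have at most $w$ non-zero entries in each of the $t$ copies of $\Z_q^Y$.

For $\ell\in\mathcal L$ and $i\in[t]$, let $\ell^{(i)}$ be the element that has the coefficient of $y_0$ in the factor $\Z_q$, the other coefficients of $\ell$ in the $i$th copy of $\Z_q^Y$, and zeros elsewhere. A \emph{noise vector} is a sum of at most $K/200$ terms $a\ell^{(i)}$, where each $a$ is an integer with $|a|\leq q/K$.

We also need shifts $s_1,\ldots,s_r$. In cases (i) and (ii), let $s_1=1/2$ and let the other shifts be 0. In case (iii), let the 49 columns of shifts be $(0,i/7,j/7)$ for $0\leq i,j\leq6$. The edges are all tuples of vertices of the form
\[
(\theta_j+\lfloor qs_j\rfloor e_0+\eta_j)_{j=1}^r,
\]
where $(\theta_j)$ is a configuration of vertices and the $\eta_j$ are noise vectors.

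These tuples may have repeated entries. To get an $r$-uniform hypergraph, replace each vertex by $rc$ copies, and replace each tuple by all sets of $r$ distinct copies of its entries. A proper colouring of the tuples lifts to the copies. Conversely, in a proper $c$-colouring of the copies each vertex has $r$ copies of one colour, and giving it this colour leaves no tuple monochromatic. So we may argue about the tuples.

Since $\log N\leq K^{\varepsilon}$, the running time and the final number $n$ of vertices are at most $2^{O(tK^{2\varepsilon})}$. This is quasi-polynomial in $N$. Thus $\log n\leq K^{2+3\varepsilon}$ in case (i), and $\log n\leq K^{1+3\varepsilon}$ in the other cases. As $\varepsilon$ is arbitrary, it suffices to show that satisfiable formulas give $k$-colourable hypergraphs and that no-instances give hypergraphs that are not $c$-colourable.

\medskip\noindent\emph{Completeness.}
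Let $y$ be the assignment from the first part of Lemma~\ref{lem:forms}. Consider the homomorphism to $\mathbb R/\Z$ given by
\[
(x_0,x_1,\ldots,x_t)\mapsto\frac1q\Bigl(x_0+\sum_{i=1}^t\langle x_i,y\rangle\Bigr).
\]
It sends every noise vector to within $1/200$ of 0. Hence the image $(z_j)$ of an edge is a configuration plus the shifts $s_j$, up to an error of at most $1/100$ in each entry.

In cases (i) and (ii), colour by five half-open arcs of length $1/5$. The sum $z_1-2z_2+z_3$ in case (i), or the alternating sum of the $2\times2$ array in case (ii), is within $4/100$ of $1/2$. If all the $z_j$ lay in one arc, then it would be within $2/5$ of 0. So no edge is monochromatic.

In case (iii), colour by two half-open arcs of length $1/2$. Before the errors are added, some column has its second and third entries within $1/14$ of the points obtained by adding $1/3$ and $2/3$ to its first entry. The three points of this column therefore cut the circle into arcs of length at most $1/3+1/7+2/100<1/2$. So they receive both colours.

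\medskip\noindent\emph{An auxiliary game.}
From now on $\Phi$ is a no-instance. For each form $\ell$ fix a set $Y_\ell\subseteq Y$ of exactly $w$ variables that contains all its variables other than $y_0$. For each $y\in Y_\ell$ fix a chain of subgroups of $\Z_q^Y$,
\[
\Z_q^{Y_\ell}=H_0=H_1\supset H_2\supset\cdots\supset H_m=\Z_q^{\{y\}},\qquad m=(w-1)b+1,
\]
in which each proper inclusion has index $p$. To this chain we associate a path of \emph{nodes}
\[
\ell,\ (\ell,y,1),\ \ldots,\ (\ell,y,m-1),\ y,
\]
with positions $0,\ldots,m$ and groups $H_0,\ldots,H_m$. Different paths can share only their first or last nodes.

A \emph{link} is a pair of consecutive nodes on a path. In the first link of a path we call $\ell$ the \emph{rare} end. In every other link the rare end is the later node. The remaining end is the \emph{common} end. Thus the group of the rare end has index 1 or $p$ in the group of the common end. To choose a random link, draw $\ell$ from the distribution of Lemma~\ref{lem:forms}, then a uniform $y\in Y_\ell$, and then a uniform link on their path.

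For each non-zero $\kappa\in\Z_q$ we define a game $\mathcal G_\kappa$. The two ends of a random link are sent to the two provers in random order. Each prover answers with a character of the group of the node it receives. We identify characters of $\Z_q^{Y'}$ with assignments to $Y'$ in the usual way. An answer to a node $\ell\in\mathcal L$ is \emph{bad} if, together with $y_0=\kappa$, it gives $|\ell|>K$. The provers win if their characters agree on the group of the rare end and neither answer is bad.

We claim that they lose with probability at least $1/(2w^2m)$. Fix deterministic strategies. Label the nodes in even positions by the first prover's answers, and the other nodes by the second prover's answers. The labels of the nodes $y$, together with $y_0=\kappa$, form an assignment. With probability at least $1/w$ it gives $|\ell|>K$. For such an $\ell$, the label of the node $\ell$ is either bad or differs from the assignment at some $y\in Y_\ell$. All groups on the path from $\ell$ to $y$ contain $\Z_q^{\{y\}}$. So in both cases the provers lose on some link of some path starting at $\ell$, in one of the two orders. This proves the claim.

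There are at most $q^w$ answers, and $m=O(\log K)$. By Theorem~\ref{thm:pcp}(a), for large $K$ and all $R$,
\begin{equation}\label{eq:rep}
\text{the $R$-fold repetition of $\mathcal G_\kappa$ has value at most $2^{-\tau R}$, where $\tau=1/\log^5K$.}
\end{equation}

\medskip\noindent\emph{Finding characters.}
Suppose that the hypergraph has a proper $c$-colouring. Let $\beta=K/(400t)$, and note that $\beta\leq\tau/(4p)$. Choose $t$ independent random links. From each of them, independently, take the rare end with probability $\beta$ and the common end otherwise. This gives a tuple $U$ of $t$ nodes. Let $G_U$ be the product of $\Z_q$ and the groups of these nodes. All elements of $G_U$ are vertices.

Call a coordinate $i$ \emph{noisy} if its node is a form $\ell_i\in\mathcal L$. Forms occur only as rare ends. So by Markov's inequality, with probability at least $1/2$ there are at most $K/200$ noisy coordinates. Fix such a tuple $U$, and let $A$ be a colour class of density at least $1/c$ in $G_U$.

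Let $\eta=\sum_ia_i\ell_i^{(i)}$, where $i$ ranges over the noisy coordinates and the $a_i$ are independent uniform integers in $[-q/K,q/K]$. This is a noise vector in $G_U$. For $\theta\in G_U$ put
\[
g(\theta)=\Pr_\eta[\theta+\eta\in A]\qquad\text{and}\qquad g_0(\theta)=\Ex_{a\in\Z_q}g(\theta+ae_0).
\]
Take a random configuration in $G_U$. Since $A$ contains no edge, $\Ex\prod_jg(\theta_j+\lfloor qs_j\rfloor e_0)=0$. If we replace $g$ by $g_0$, then the shifts have no effect, and the expectation is at least $c^{-O(\log K)}$ by the second part of Lemma~\ref{lem:count}. Make this replacement one factor at a time. By the first part of that lemma, $g-g_0$ has a Fourier coefficient of absolute value at least $2^{-D}$, for an integer
\[
D=O(K^{1-\varepsilon}\log K)
\]
that does not depend on $U$.

The Fourier coefficients of $g-g_0$ equal those of $g$ when $\chi(e_0)\neq1$, and they vanish otherwise. Also $\hat g(\chi)=\widehat{1_A}(\chi)\Ex_\eta\chi(\eta)$. So there is a character $\chi_U$ of $G_U$ such that
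\begin{equation}\label{eq:char}
\Bigl|\Ex_{\theta\in G_U}1_A(\theta)\overline{\chi_U(\theta)}\Bigr|\geq2^{-D},\qquad
\Bigl|\Ex_\eta\chi_U(\eta)\Bigr|\geq2^{-D},
\end{equation}
and $\chi_U(e_0)=e^{2\pi\mathrm i\kappa/q}$ for some $\kappa\neq0$. We choose $A$ and $\chi_U$ as functions of the tuple $U$ alone. Fix the most likely pair $(A,\kappa)$, and call $U$ \emph{good} if it produces this pair. Then $U$ is good with probability at least $1/(2cq)$.

For good $U$, the restrictions of $\chi_U$ to the $t$ factors are answers in $\mathcal G_\kappa$ to the nodes of $U$. At most $D$ of these answers are bad. Indeed, $\Ex_\eta\chi_U(\eta)$ is a product over the noisy coordinates. If the answer in such a coordinate gives its form a value $x$ with $|x|>K$, then the corresponding factor satisfies
\[
\Bigl|\Ex_ae^{2\pi\mathrm iax/q}\Bigr|\leq\frac{1}{(2\lfloor q/K\rfloor+1)\,|\sin(\pi x/q)|}\leq\frac Kq\cdot\frac q{2|x|}\leq\frac12.
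\]

\medskip\noindent\emph{Comparing characters.}
Fix the $t$ links, and let $W$ be the product of $\Z_q$ and the groups of their common ends. For good $U$, define $\psi_U\colon W\to\mathbb C$ to be $[W:G_U]\,\chi_U$ on $G_U$ and zero elsewhere. By \eqref{eq:char}, we can multiply $\psi_U$ by a number of modulus 1 so that $\langle1_A,\psi_U\rangle$ is real and at least $2^{-D}$. Here the inner product uses the uniform measure on $W$. If $U$ is not good, put $\psi_U=0$. By Cauchy--Schwarz,
\[
2^{-2D}\Pr[U\text{ is good}\mid\text{links}]^2\leq\Bigl\|\Ex_U\psi_U\Bigr\|_2^2=\Ex_{U,U'}\langle\psi_U,\psi_{U'}\rangle,
\]
where $U$ and $U'$ are sampled independently from the same links.

Let $d$ be the number of coordinates in which both $U$ and $U'$ take the rare end. Let $I$ be the set of coordinates in which exactly one of them does. Let $\mathcal E$ be the event that both are good and that $\chi_U=\chi_{U'}$ on $G_U\cap G_{U'}$. By orthogonality of characters, $\langle\psi_U,\psi_{U'}\rangle=0$ outside $\mathcal E$. On $\mathcal E$ its absolute value is
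\[
\frac{[W:G_U]\,[W:G_{U'}]}{[W:G_U\cap G_{U'}]}\leq p^d.
\]
Averaging over the links, we get
\begin{equation}\label{eq:lower}
\frac{2^{-2D}}{(2cq)^2}\leq\Ex\bigl[p^d\,1_{\mathcal E}\bigr].
\end{equation}

We now bound the right-hand side from above. Condition on $I$ and on all random choices outside $I$; this fixes $d$. In the coordinates of $I$, the nodes of $U$ and $U'$ are distributed as the questions in $|I|$ independent copies of $\mathcal G_\kappa$. Let one prover answer according to $\chi_U$ and the other according to $\chi_{U'}$. On $\mathcal E$ they win in all coordinates of $I$ outside some set $J$ of size at most $2D$. There are at most $(t+1)^{2D}$ such sets. For each of them, \eqref{eq:rep} bounds the probability of winning on $I\setminus J$ by $2^{2D-\tau|I|}$. Therefore
\[
\Ex\bigl[p^d\,1_{\mathcal E}\bigr]\leq(2t+2)^{2D}\,\Ex\bigl[p^d\,2^{-\tau|I|}\bigr].
\]
The last expectation factorises over the coordinates. Using $1-2^{-\tau}\geq\tau/2$ and $\beta\leq\tau/(4p)$, we see that it equals
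\[
\bigl(1-2\beta(1-\beta)(1-2^{-\tau})+(p-1)\beta^2\bigr)^t\leq\bigl(1-\beta\tau/2+p\beta^2\bigr)^t\leq e^{-\beta\tau t/4}=e^{-\tau K/1600}.
\]
Together with \eqref{eq:lower} this gives $K/\log^5K=O(K^{1-\varepsilon}\log^2K)$, which is false for large $K$. Hence there is no proper $c$-colouring.
\end{proof}

\begin{remark}\label{rem:half}
The number $t$ of coordinates is proportional to the index $p$ in the chains of subgroups. In case (i) we take $q$ prime in order to use~\cite{EG}, and this is the only reason for the exponent $1/2$. Suppose that the second part of Lemma~\ref{lem:count} holds for progressions in groups of exponent dividing $3^b$, with the bound $c^{-\operatorname{poly}(b)}$. Then the same proof gives $\gamma=1$ for 3-uniform hypergraphs.
\end{remark}

\section{Reduction using a torus}\label{sec:torus}

The colourings by arcs in the previous section are not LO colourings, so Theorem~\ref{thm:lo} needs another idea. In an LO colouring, two vertices of the same colour force the third vertex of their edge to have a larger colour. We attach such third vertices to the edges of a graph of large chromatic number. Each of them stands for a short list of answers in the clause--variable game, so an LO colouring with few colours has to select one of these lists. The following lemma provides a graph that is small enough.

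\begin{lemma}\label{lem:torus}
For positive integers $\lambda$ and $R$, put $M=216\lambda R$ and $d=\lambda M$. In time $M^{O(d)}$ we can construct a graph $T$ on $\Z_M^d$, maps $\phi_x\colon\Z_M^d\to\{1,2,3\}$ for $x\in[7^R]$, and a set $S_e\subseteq[7^R]$ for each edge $e$ of $T$, such that:
\begin{enumerate}
\item $T$ is not $2^\lambda$-colourable.
\item If $x\notin S_e$, then $\phi_x$ gives different colours to the two ends of $e$.
\item $|S_e|\leq2d$ for every edge $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf e_1,\ldots,\mathbf e_d$ be the unit vectors. Join $z$ to $z+(M/2)\mathbf e_i+\delta$ for every $i$ and every $\delta\in\{-1,0,1\}^d$. We verify the three properties in turn.
\begin{enumerate}
\item Let $A_0$ be an independent set, and put $A_i=A_{i-1}\cup(A_{i-1}+\mathbf e_i)$. Then $A_{i-1}\subseteq A_0+\{0,1\}^d$, so no two points of $A_{i-1}$ differ by $(M/2)\mathbf e_i$. Hence a line in direction $i$ that meets $A_{i-1}$ contains at most $M/2$ of its points, and it gains at least one point in $A_i$. It follows that $|A_i|\geq(1+2/M)|A_{i-1}|$. Thus $|A_0|\leq(1+2/M)^{-d}M^d\leq3^{-\lambda}M^d$.

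\item We will choose a vector $w_x\in\{-1,1\}^d$ for each $x$. Cut $\Z_M$ into three intervals of size $M/3$, and let $\phi_x(z)$ record which of them contains $\langle w_x,z\rangle$. For an edge $e$ given by $\delta$, let $S_e$ be the set
\[
S(\delta)=\{x:|\langle w_x,\delta\rangle|>M/6\},
\]
where this inner product is computed over the integers. If $x\notin S_e$, then the values of $\langle w_x,\cdot\rangle$ at the ends of $e$ are at cyclic distance at least $M/2-M/6=M/3$. So they lie in different intervals.

\item For a uniformly random $w_x$, Hoeffding's inequality gives
\[
\Pr[x\in S(\delta)]\leq2e^{-M^2/(72d)}=2e^{-3R}\leq7^{-R}.
\]
Choose the vectors one at a time, each time minimising $\sum_\delta2^{|S(\delta)|}$ by exhaustive search. This sum starts at $3^d$, and each step multiplies it by at most $1+7^{-R}$. So it ends below $3^{d+1}\leq2^{2d}$.\qedhere
\end{enumerate}
\end{proof}

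\begin{proof}[Proof of Theorem~\ref{thm:lo}]
Let $\lambda=\lceil\log N\rceil$ and $R=\lceil3\lambda/\varepsilon_0\rceil$, and apply Lemma~\ref{lem:torus}. For each $R$-tuple $u$ of clauses, identify the answers to $u$ with $[7^R]$. Answers to $u$ and $u'$ are \emph{consistent} if, in each of the $R$ positions, they agree on the variables shared by the two clauses in that position.

For each $u$, the hypergraph has a vertex $(u,z)$ for each vertex $z$ of $T$, and a vertex $(u,e)$ for each edge $e$ of $T$. It has two kinds of edges:
\begin{enumerate}
\item $\{(u,z),(u,z'),(u,e)\}$ for each edge $e=\{z,z'\}$ of $T$;
\item $\{(u,e),(u',e'),(u,z)\}$ for every $z$, whenever $u\neq u'$ and no answer to $u$ in $S_e$ is consistent with an answer to $u'$ in $S_{e'}$.
\end{enumerate}
The running time and the number $n$ of vertices are at most $N^{O(R)}M^{O(d)}=2^{O(\lambda^3\log\lambda)}$. Thus $\lambda\geq(\log n)^{1/3-\varepsilon}$ for large $N$.

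Suppose that $\Phi$ is satisfiable, and let $x_u$ be the answer to $u$ given by a fixed satisfying assignment. Colour $(u,z)$ by $\phi_{x_u}(z)\in\{1,2,3\}$. Colour $(u,e)$ by 4 if $x_u\in S_e$, and by 0 otherwise. In an edge of the first kind, either $(u,e)$ has colour 4, or it has colour 0 and the other two colours differ. In an edge of the second kind, at most one vertex has colour 4, because $x_u$ and $x_{u'}$ are consistent. If none does, then $(u,z)$ is the only vertex with a non-zero colour. So we have an LO 5-colouring.

Now let $\Phi$ be a no-instance, and suppose that there is an LO colouring with $2^\lambda$ colours. For each $u$, Lemma~\ref{lem:torus} gives an edge $e_u=\{z_u,z_u'\}$ of $T$ such that $(u,z_u)$ and $(u,z_u')$ have the same colour. Hence $(u,e_u)$ has a larger colour than $(u,z_u)$. Let $\mathcal U$ be the set of those $u$ for which $(u,e_u)$ has the most frequent colour. It contains at least a $2^{-\lambda}$ fraction of all tuples, and in particular at least two of them.

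Let $u,u'\in\mathcal U$ be distinct. The largest colour in $\{(u,e_u),(u',e_{u'}),(u,z_u)\}$ occurs twice, so this set is not an edge. Therefore $S_{e_u}$ and $S_{e_{u'}}$ contain consistent answers. In particular these sets are non-empty, so the same conclusion holds when $u=u'$.

This gives strategies for the $R$-fold repeated game. On question $u\in\mathcal U$, the first prover answers with a uniformly random element of $S_{e_u}$. On question $v$, the second prover samples $u'$ from the distribution of the first question given $v$. If $u'\in\mathcal U$, it answers with the restriction to $v$ of a uniformly random element of $S_{e_{u'}}$. By Cauchy--Schwarz, $u$ and $u'$ both lie in $\mathcal U$ with probability at least $2^{-2\lambda}$. So the provers win with probability at least $2^{-2\lambda}/(2d)^2$. Since $d=O(\lambda^3)$, this exceeds $2^{-3\lambda}\geq2^{-\varepsilon_0R}$ for large $N$, a contradiction.
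\end{proof}

\begin{remark}
The same graph gives Theorem~\ref{thm:main} with $r=4$, $k=3$ and $\gamma=1/3$. Keep only the vertices $(u,z)$. Whenever $(u,e)$ and $(u',e')$ lie in an edge of the second kind, form a 4-element edge from the ends of $e$ over $u$ and the ends of $e'$ over $u'$. If $\Phi$ is satisfiable, then the maps $\phi_{x_u}$ colour at least one of these two pairs properly. For a no-instance, argue as above, with $\mathcal U$ defined by the most frequent colour of $(u,z_u)$.
\end{remark}

\section{Concluding remarks}

Unless NP has quasi-polynomial-time algorithms, the logarithmic bound of~\cite{HMNZ} is an exception among colouring problems on 3-uniform hypergraphs. It fails for LO $k$-colourable hypergraphs as soon as $k\geq5$. Our reductions say nothing about $k=3$ and $k=4$, or about whether $\log n$ is the right order for $k=2$.

For proper colourings, we have not reached $n^{\Omega(1)}$ colours. The immediate obstacle is that a vertex in Section~\ref{sec:mod} lists $t$ independent questions, each of which takes at least $\log N$ bits. It would also be interesting to obtain the exponent $1-\varepsilon$ for 3-uniform hypergraphs, perhaps through Remark~\ref{rem:half}, and to lower the promise in that case from five colours to two.

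\end{document}
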